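\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The largest sections of the cube]{Negative moments of the maximum norm
and the largest sections of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest volume of a $k$-dimensional section of the cube
$[-1,1]^n$ for all $n$ and $k$. If $n=mk+r$ with $0\le r<k$, this volume is
$2^k m^{(k-r)/2}(m+1)^{r/2}$, and for $n\ge 2k$ it is attained only by
subspaces spanned by diagonals of $k$ coordinate blocks of nearly equal
size. The answer was known when $k$ divides $n$, when $n\le 2k$, and when
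$k=2$. An estimate for moments with exponent $-1$, applied to
planar marginals of a maximal section, shows that its facets cannot be nearly
parallel. We combine this with a remainder term in the Brascamp--Lieb
estimate that does not deteriorate with the dimension. As an application, we
get the best bound for marginal densities of product measures in every
dimension and codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q_n=[-1,1]^n$ be the unit ball of $\ell_\infty^n$, and let $H$ be a
$k$-dimensional subspace of $\R^n$. Vaaler \cite{V} proved that
$\vol_k(Q_n\cap H)\ge 2^k$. The largest hyperplane section was found by Ball
\cite{B1}, who then used the Brascamp--Lieb inequality \cite{BL} to show in
\cite{B2} that
\begin{equation}\label{ball}
2^{-k}\vol_k(Q_n\cap H)\le \min\big\{(n/k)^{k/2},\ 2^{(n-k)/2}\big\}.
\end{equation}
The first bound is attained when $k$ divides $n$, and the second when
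$n\le 2k$. The problem of finding the maximum for the other pairs $(n,k)$
dates from that paper (see the surveys \cite{NT,Z}). Write $n=mk+r$ with
$0\le r<k$, split the coordinates into $r$ blocks of size $m+1$ and $k-r$
blocks of size $m$, and let $H$ be spanned by the diagonals of the blocks.
For this subspace the left-hand side of \eqref{ball} equals
$$C(n,k)=m^{(k-r)/2}(m+1)^{r/2}.$$
The conjecture that no section is larger is stated by Ivanov and Tsiutsiurupa
\cite{IT}, who proved it for $k=2$. To our knowledge, the remaining cases,
beginning with $k=3$ and $n=7$, were open. We prove the conjecture for all
$n$ and $k$.

The volume of a section is a negative moment of the maximum norm:
\begin{equation}\label{polar}
\vol_k(Q_n\cap H)=\frac1k\int_{S^{n-1}\cap H}\|\theta\|_\infty^{-k}\,d\theta .
\end{equation}
Koldobsky \cite{K} extended the Blaschke--Levy representation to negative
exponents in order to handle such norms, and used the positivity of the
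representing measure to compare negative moments of maxima of stable
variables. We consider a point distributed uniformly in a maximal
section. For the exponent $-1$ polar coordinates express a negative moment
of a planar marginal through volumes of hyperplane sections. In our situation these are
$(k-1)$-dimensional sections of the cube, so they are controlled by induction
on $k$. Only planar marginals are needed, and there the representation
reduces to the same elementary formula.

In Section 2, we maximize a suitably normalized volume over all $n$ at once,
and use negative moments to show that the facets of a maximizer cannot form a
tight cluster. The first order conditions used there, and the device of
replacing one vector of a frame by another, come from \cite{IT}.

In Section 3, we follow Barthe's transportation proof \cite{Ba} of the
Brascamp--Lieb inequality and keep a remainder, which is a sum over pairs of
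facets. A stability version of the determinant inequality in that proof was
used earlier by B\"or\"oczky and Hug \cite{BH}. We need one with constants
independent of the dimension.

In Section 4, we show that the remainder covers the gap between
$(n/k)^{k/2}$ and $C(n,k)$. The reason is that the squared cosines of the
angles between one vector of the frame and all the vectors add up to about
$n/k$, so they cannot all be near $0$ or $1$ unless this number is near an
integer. We conclude with the sharp form of the bounds of Rudelson and
Vershynin \cite{RV} and of Livshyts, Paouris and Pivovarov \cite{LPP} for
marginal densities.

\section{Extremal systems and negative moments of norms}

We write $(x,y)$ for the scalar product and $|x|$ for the Euclidean norm. We
use freely the Brunn--Pr\'ekopa theorem that marginals of log-concave
functions are log-concave. For a system of vectors $V=(v_1,\dots,v_n)$
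spanning $\R^k$, put
$$K(V)=\{x\in\R^k:\ \max_i|(v_i,x)|\le1\},$$
$$\Phi(V)=2^{-k}\vol_k(K(V))\,\det\Big(\sum_i v_i\otimes v_i\Big)^{1/2}.$$
Then $\Phi(V)=2^{-k}\vol_k(Q_n\cap H)$, where $H$ is the range of the map
$x\mapsto((v_i,x))_{i\le n}$. The number $\Phi(V)$ is not affected by
invertible linear maps or by changes of signs of the vectors.

Fix an integer $m\ge2$, and define $A,B>0$ by
$$A^2=m(1+1/m)^{-m},\qquad B^2=1+1/m .$$
Thus $A^2B^{2t}=t$ for $t=m$ and $t=m+1$, and $A^kB^n=C(n,k)$ when
$mk\le n<(m+1)k$. We shall prove by induction on $k$ that
\begin{equation}\label{main}
\Phi(V)\le A^kB^n\qquad\text{for all $n$ and all $V$.}
\end{equation}
For $k=1$ we have $\Phi(V)^2=\sum v_i^2/\max v_i^2\le n\le A^2B^{2n}$, by
convexity of $t\mapsto B^{2t}$. Equality holds only if $n\in\{m,m+1\}$ and
all the $|v_i|$ are equal. From now until Theorem 1 we assume that $k\ge2$
and that \eqref{main} holds in dimension $k-1$.

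By \eqref{polar}, the volume of a section depends continuously on $H$, and
for fixed $k$ it is $O(n^{k/2})$. Hence the ratio $\Phi(V)/(A^kB^n)$ attains
its maximum over all $n$ and $V$. A basis repeated $m$ times shows that the
maximum is at least $1$.

\begin{definition}
A system $V$ is called extremal if it maximizes $\Phi(V)/(A^kB^n)$ among
spanning systems of all lengths $n$ in $\R^k$, and
$\sum_i v_i\otimes v_i=I$.
\end{definition}

Fix an extremal system. Let $K=K(V)$, let $X$ be uniformly distributed in
$K$, and put
$$X_i=(v_i,X),\qquad c_i=|v_i|^2,\qquad D_{ij}=c_ic_j-(v_i,v_j)^2 .$$

\begin{lemma}\label{basic}
For all $i,j$ and every unit vector $e$,
$$\frac1{m+1}\le c_i\le\frac1m,\qquad |c_i-c_j|\le D_{ij},\qquad
\frac{\vol_{k-1}(K\cap e^\perp)}{\vol_k(K)}\le\frac1{2A}.$$
\end{lemma}

\begin{proof}
None of the following operations makes $K$ smaller. Adding a copy of $v_i$
changes the determinant to $1+c_i$, so $1+c_i\le B^2$. Deleting $v_i$ changes
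it to $1-c_i>0$, so $1-c_i\le B^{-2}$. Replacing $v_i$ by a copy of $v_j$
changes it to $1+c_j-c_i-D_{ij}$, which must be at most $1$. This gives the
first two assertions.

The body $K\cap e^\perp$ corresponds to the projections of the $v_i$ onto
$e^\perp$. By the induction hypothesis its volume is at most
$2^{k-1}A^{k-1}B^n$, while $\vol_k(K)\ge2^kA^kB^n$.
\end{proof}

Put $\lambda_j=1/c_j\in[m,m+1]$ and $\mu_{ij}=(v_i,v_j)/c_j$, and let $n_j$
be the number of indices $i$ with $v_i=\pm v_j$. The normalization of the
system gives
\begin{equation}\label{sums}
\sum_j c_j=k,\qquad \sum_i\mu_{ij}^2=\lambda_j .
\end{equation}
The inequality $c_i-c_j\le D_{ij}$ and the bound $1-\mu^2\le2(1-\mu)$ imply
\begin{equation}\label{exch}
\frac{c_i}{c_j}\le1+\frac{1-\mu_{ij}^2}{\lambda_j-1},\qquad
|v_i-v_j|^2\le\frac{2(1-\mu_{ij})}{\lambda_j-1}.
\end{equation}
Also, since $|v_i-v_j|^2|v_i+v_j|^2=4D_{ij}+(c_i-c_j)^2$,
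\begin{equation}\label{wedge}
4D_{ij}\le|v_i-v_j|^2|v_i+v_j|^2\le4D_{ij}(1+D_{ij}/4).
\end{equation}

The next lemma is the first order condition from \cite{IT}. We include its
short proof.

\begin{lemma}\label{facet}
For each $j$ the set $F_j=\{x\in K:(v_j,x)=1\}$ is a facet of $K$ with
centroid $v_j/c_j$, and
$$\frac{\vol_{k-1}(F_j)}{|v_j|\vol_k(K)}=\frac{n_jc_j}2 .$$
If $v_i\ne\pm v_j$, then $v_i,v_j$ are linearly independent and
$|\mu_{ij}|<1$.
\end{lemma}

\begin{proof}
Replace all the $n_j$ vectors $\pm v_j$ by $\pm(v_j+ty)$, where $y\in\R^k$.
At $t=0$ the derivative of the determinant is $2n_j(v_j,y)$. The two moving
hyperplanes differ from all the fixed ones, and their outer normal velocity
at the points $\pm x$, $x\in F_j$, is $-(x,y)/|v_j|$. So the volume is
differentiable at $t=0$, with derivative $-2|v_j|^{-1}\int_{F_j}(x,y)\,dx$.
Since the derivative of $\Phi$ vanishes for every $y$,
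$$\frac2{|v_j|\vol_k(K)}\int_{F_j}x\,dx=n_jv_j .$$
Taking the scalar product with $v_j$, we find the volume of $F_j$, and then
its centroid. Parallel vectors that both define facets agree up to sign.
Finally, if $v_i\ne\pm v_j$, then $\mu_{ij}$ is the mean over $F_j$ of the
non-constant function $(v_i,x)$, whose values lie in $[-1,1]$.
\end{proof}

Now we bring in negative moments. Every non-negative even function $g$ on the
plane that is homogeneous of degree $-1$ and continuous outside the origin is
a positive definite distribution, and every two-dimensional normed space
embeds in $L_{-1}$; see \cite[Lemma 3 and Corollary 1]{K}. In terms of
integrals over lines, the corresponding representation is
\begin{equation}\label{BLrep}
\int_{\R^2}g(y)f(y)\,dy=\frac12\int_{S^1}g(\theta)
\Big(\int_\R f(s\theta)\,ds\Big)d\theta .
\end{equation}
By polar coordinates, it holds for all measurable $f\ge0$.

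\begin{lemma}\label{neg}
Let $X_E$ be the orthogonal projection of $X$ onto a two-dimensional subspace
$E$. Let $N_1\le N_2$ be norms on $E$, and let
$\Omega=\{y\in E:N_1(y)\le1<N_2(y)\}$. Then
$$\Pp(X_E\in\Omega)\le\E\,N_1(X_E)^{-1}-\E\,N_2(X_E)^{-1}
\le\frac1{4A}\int_\Omega\frac{dy}{|y|}.$$
\end{lemma}

\begin{proof}
The density $f$ of $X_E$ is even and log-concave. So it is non-increasing on
rays, and $tf(t\theta)\le\frac12\int_\R f(s\theta)\,ds$ for $t>0$. The ray in
a unit direction $\theta$ meets $\Omega$ in an interval of length
$g(\theta)$, where $g=N_1^{-1}-N_2^{-1}$. Integrating over this interval and
then over $\theta$, and using \eqref{BLrep}, we get the first inequality.

If $e\in E$ is a unit vector orthogonal to $\theta$, then
$\int_\R f(s\theta)\,ds=\vol_{k-1}(K\cap e^\perp)/\vol_k(K)\le1/(2A)$. The
second inequality follows from \eqref{BLrep}, because
$\int_{S^1}g=\int_\Omega|y|^{-1}dy$.
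\end{proof}

Lemma \ref{neg} estimates the volume that is lost when several facets are
merged into one.

\begin{lemma}\label{merge}
Let $J$ be a set of $N$ indices, and let $\delta_i=\pm1$ for $i\in J$. Put
$$v=\frac1N\sum_{i\in J}v_i,\quad w=\frac1N\sum_{i\in J}\delta_iv_i,\quad
\Lambda=N|v|^2,\quad \beta=\sum_{i\in J}|v_i-v|^2 .$$
Suppose that $v\ne0$ and $\beta<1$, and let $d$ be the distance from $w$ to
the line $\R v$. Then $\Lambda\le1$ and
$$A\Lambda^2d\le\frac\beta{1-\beta}.$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
$N|v|^4\le\sum_{i\in J}(v_i,v)^2\le|v|^2$, so $\Lambda\le1$. We may assume
that $d>0$. Let $u_+$ and $u_-$ be the averages of the vectors $v_i$ with
$\delta_i=1$ and $\delta_i=-1$. Then $v=au_++(1-a)u_-$ and
$w=au_+-(1-a)u_-$ for some $a\in(0,1)$. For $t>0$ consider the following
norms on the plane spanned by $v$ and $w$:
$$N_1(y)=\max\{|(u_+,y)|,|(u_-,y)|\},\qquad
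N_2(y)=\max\{N_1(y),e^t|(v,y)|\}.$$
If $N_1(y)\le1$ and $(v,y)=1-s$, then $|(w,y)-(2a-1)|\le s$ and
$|y|\ge(1-s)/|v|$. The Jacobian of $y\mapsto((v,y),(w,y))$ is $|v|d$, and
$N_1(X_E)\le1$ always. Lemma \ref{neg} therefore gives
$$\Pp\big(|(v,X)|>e^{-t}\big)\le\frac1{Ad}\int_0^{1-e^{-t}}\frac{s\,ds}{1-s}
\le\frac{t^2}{2Ad}.$$

Replace every $v_i$, $i\in J$, by $e^tv$. The new body contains
$K\cap\{|(v,x)|\le e^{-t}\}$. The new sum of tensor squares is
$I-S+N(e^{2t}-1)v\otimes v$, where $S=\sum_{i\in J}(v_i-v)\otimes(v_i-v)$ has
trace $\beta$. Since $\det(I-S)\ge1-\beta$ and $(I-S)^{-1}\ge I$, the new
determinant is at least
$$(1-\beta)\big(1+\Lambda(e^{2t}-1)\big)\ge(1-\beta)e^{2\Lambda t}.$$
By extremality, $(1-\beta)e^{2\Lambda t}\,\Pp(|(v,X)|\le e^{-t})^2\le1$.

Put $h=A\Lambda^2d$ and choose $t$ so that $e^{\Lambda t}=1+h$. Since
$\log(1+h)\le h/\sqrt{1+h}$, we have $t^2/(2Ad)\le h/(2+2h)$. Hence
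$(1-\beta)(1+h/2)^2\le1$, and so $(1-\beta)(1+h)\le1$.
\end{proof}

For two vectors this gives an explicit separation.

\begin{lemma}\label{pair}
If $v_i\ne\pm v_j$, then
$$1-|\mu_{ij}|\ge R(\lambda_j)\,|\mu_{ij}|^3,\qquad\text{where }\
R(\lambda)=\frac{8A^2(\lambda-1)}{\lambda^4}.$$
\end{lemma}

\begin{proof}
We may assume that $\mu=\mu_{ij}\ge0$. Write $\lambda=\lambda_j$ and
$\nu=1-\mu$. Since $A^2\le\lambda$ and $\lambda\ge2$, we have
$R(\lambda)\le1$, and the claim is obvious for $\nu>3/8$.

Let $\nu\le3/8$, and apply Lemma \ref{merge} to $J=\{i,j\}$ with opposite
signs. Here $\beta=|v_i-v_j|^2/2$, $\Lambda=|v_i+v_j|^2/2$ and
$d^2=D_{ij}/(2\Lambda)$. Put $\gamma=(\lambda-1)\beta$, so that
$0<\beta\le\gamma\le\nu$ by \eqref{exch}. By \eqref{wedge},
$D_{ij}\le\Lambda\beta\le\beta$ and $d^2\ge\beta/(2+\beta/2)$. Therefore
$$A^2\Lambda^4(1-\beta)^2\le2\beta(1+\beta/4).$$
Now $\lambda\Lambda=2\mu+\gamma+\beta\ge(2\mu+\gamma)(1+\beta/2)$ and
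$(1+\beta/2)^4(1-\beta)^2\ge(1-\beta^2)^2$, so
$$16\ge R(\lambda)\,\frac{(2\mu+\gamma)^4}\gamma\cdot
\frac{(1-\beta^2)^2}{1+\beta/4}.$$
The first fraction decreases in $\gamma$ on $(0,\nu]$, so it is at least
$(2-\nu)^4/\nu\ge16\mu^2/\nu$. The second is at least
$1-2\nu^2-\nu/4\ge\mu$.
\end{proof}

\section{A remainder term in the Brascamp--Lieb estimate}

Put $\varphi(t)=t-1+e^{-t}$ for $t\ge0$, and $\varphi(t)=0$ for $t<0$.
Without its last term, the following is the determinant inequality of Ball
and Barthe.

\begin{lemma}\label{det}
For all real $s_1,\dots,s_n$,
$$\log\det\Big(\sum_ie^{s_i}v_i\otimes v_i\Big)\ge\sum_ic_is_i
+\sum_{i,j}(v_i,v_j)^2\varphi(s_j-s_i).$$
\end{lemma}

\begin{proof}
Consider the continuous function
$$F(t)=\log\det\Big(\sum_ie^{\min(s_i,t)}v_i\otimes v_i\Big)
-\sum_ic_i\min(s_i,t).$$
It vanishes for $t\le\min s_i$. The matrix here equals $e^t(I-M)$, where
$M=\sum_{s_i<t}(1-e^{s_i-t})v_i\otimes v_i$ and $0\le M<I$. Since
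$(I-M)^{-1}\ge I+M$, for $t$ different from all the $s_i$ we have
$$F'(t)=\sum_{j:\,s_j>t}\big(((I-M)^{-1}v_j,v_j)-c_j\big)
\ge\sum_{i,j:\,s_i<t<s_j}(1-e^{s_i-t})(v_i,v_j)^2 .$$
It remains to integrate in $t$.
\end{proof}

Define an odd increasing function $T:(-1,1)\to\R$ by
$$\sqrt{2/\pi}\int_0^{T(x)}e^{-t^2/2}\,dt=x,$$
and let $q=T^2/2$, so that $T'=\sqrt{\pi/2}\,e^q$. Put
$$G_{ij}=\frac2{n_jc_j}\,\E\,\varphi\Big(q(X_j)-q(X_i)
+\frac12\log\frac{c_j}{c_i}\Big),\qquad
\Gamma_j=\sum_i\mu_{ij}^2G_{ij}.$$
Let $\eta(\lambda)=\log\lambda-\log(A^2B^{2\lambda})$. This is the difference
between the logarithm and its chord over $[m,m+1]$.

\begin{proposition}\label{rem}
We have
$$2\log\frac{\Phi(V)}{A^kB^n}\le
\sum_jc_j^3\big(\lambda_j^2\eta(\lambda_j)-n_j\Gamma_j\big).$$
\end{proposition}

\begin{proof}
On the interior of $K$ define $\Theta(x)=\sum_i|v_i|\,T((v_i,x))\,v_i$. Its
differential is the positive definite matrix $\sum_ie^{s_i}v_i\otimes v_i$
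with $s_i=q((v_i,x))+\frac12\log(\pi c_i/2)$. In particular, $\Theta$ is
injective. Since $\sum v_i\otimes v_i=I$, we also have
$|\Theta(x)|^2\le2\sum_ic_iq((v_i,x))$. By a change of variables and Lemma
\ref{det},
\begin{align*}
(2\pi)^{k/2}&\ge\int_Ke^{-|\Theta|^2/2}\det\Theta'\,dx\\
&\ge\Big(\frac\pi2\Big)^{k/2}\prod_ic_i^{c_i/2}
\int_K\exp\Big(\sum_{i,j}(v_i,v_j)^2\varphi(s_j-s_i)\Big)dx .
\end{align*}
Jensen's inequality now gives
$2\log\Phi(V)\le\sum_jc_j\log\lambda_j-\sum_jc_j^3n_j\Gamma_j$. Finally,
$\sum_jc_j\log(A^2B^{2\lambda_j})=2\log(A^kB^n)$ by \eqref{sums}.
\end{proof}

To bound $G_{ij}$ from below we need two one-dimensional facts.

\begin{lemma}\label{quant}
If $|y|\le x<1$, then
$$q(x)-q(y)\ge\frac\pi4\log\frac{1-y^2}{1-x^2}.$$
\end{lemma}

\begin{proof}
Let $x>0$ and $T=T(x)$. The number $1-x^2$ is the standard Gaussian measure
of $\R^2\setminus[-T,T]^2$. By polar coordinates and Chebyshev's inequality
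for two decreasing functions,
$$1-x^2=\frac4\pi\int_0^1\frac{e^{-T^2(1+u^2)/2}}{1+u^2}\,du
\ge\int_0^1e^{-T^2(1+u^2)/2}\,du=\frac{\pi x}{2q'(x)} .$$
Integrate the resulting bound for $q'$ from $|y|$ to $x$.
\end{proof}

\begin{lemma}\label{logc}
Let $Y$ have a log-concave density on $[-1,1]$ and mean $\mu$, and let
$Z=1-Y^2$. Then
$$\E Z\ge\frac{2(1-\mu^2)}{3-\mu^2},\qquad \E Z^2\le2(\E Z)^2 .$$
\end{lemma}

\begin{proof}
We may assume that $\mu\ge0$. Let $f$ be the density of $Y$, and let $g$ be
the density on $[-1,1]$ that is proportional to $e^{\tau y}$ and has mean
$\mu$. Unless $f=g$ almost everywhere, the set $\{f>g\}$ is an interval with
endpoints $y_1<y_2$, and $\int(f-g)(y-y_1)(y-y_2)\,dy\le0$. Hence
$\E Z\ge\int(1-y^2)g(y)\,dy$. The last integral is $2/3$ if $\mu=0$, and
$2\mu/\tau$ otherwise.

So for the first inequality it suffices to show that $\tau\le\ell(\mu)$,
where $\ell(\mu)=\mu(3-\mu^2)/(1-\mu^2)$ is Cohen's approximation \cite{C} to
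the inverse Langevin function. Regard $\mu$ as a function of $\tau>0$. Its
derivative is the variance $1-\mu^2-2\mu/\tau$. Wherever $\tau>\ell(\mu)$, we
have
$$\frac d{d\tau}\ell(\mu)\ge\frac{3+\mu^4}{(1-\mu^2)^2}\cdot
\frac{(1-\mu^2)^2}{3-\mu^2}\ge1 .$$
Thus $\tau-\ell(\mu)$ tends to zero with $\tau$ and does not increase where
it is positive. It is therefore never positive.

The function $S(u)=\Pp(Y^2+u<1)$ is log-concave on $[0,\infty)$, and
$S(0)=1$. So $S(u+u')\le S(u)S(u')$. Integration over $u,u'\ge0$ gives the
second inequality.
\end{proof}

Put $\alpha=\pi/4$ and $a_l=\alpha^2/(l(l+\alpha))$ for $l\ge1$. The numbers
$a_1,\dots,a_5$ exceed $0.345$, $0.110$, $0.054$, $0.032$, $0.021$,
respectively, and $a_{l+1}/a_l\ge a_2/a_1>0.32$.

\begin{lemma}\label{gain}
Let $v_i\ne\pm v_j$, $\eps=1-\mu_{ij}^2$ and $z=2\eps/(2+\eps)$. If
$0<\omega\le\min\{1,(c_j/c_i)^{2/\pi}\}$, then
\begin{equation}\label{G0}
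G_{ij}\ge z\omega\sum_{l=1}^\infty a_l\big(\omega(1-2z)_+\big)^{l-1}.
\end{equation}
In particular,
\begin{equation}\label{G1}
G_{ij}\ge0.345\,z\,(m/\lambda_j)^{2/3}
\end{equation}
and
\begin{equation}\label{G2}
G_{ij}\ge\frac{0.345}{b(\eps,\lambda_j)},\qquad\text{where }\
b(\eps,\lambda)=\frac{0.68}\eps+0.98+\frac{2+\eps}{\pi(\lambda-1)} .
\end{equation}
The function $b$ decreases in each variable for $0<\eps\le1$, $\lambda\ge2$.
\end{lemma}

\begin{proof}
Let $f$ be the density of $(X_j,X_i)$, defined at every point by the volume
of the corresponding section of $K$. It is even and log-concave, so
$f(u,uy)\ge f(1,y)$ for $0\le u\le1$. Let $Y$ be the value of $(v_i,\cdot)$
at a point distributed uniformly in $F_j$. By Lemma \ref{facet}, $Y$ has the
log-concave density $2f(1,y)/(n_jc_j)$ on $[-1,1]$, and its mean is
$\mu_{ij}$. For every even function $h\ge0$ on the square,
$$\E\,h(X_j,X_i)\ge2\int_0^1\int_{-1}^1h(u,uy)f(1,y)\,u\,dy\,du
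=\frac{n_jc_j}2\,\E\,h(U,UY),$$
where $U\ge0$ is independent of $Y$ and $U^2$ is uniform on $[0,1]$. Put
$L=\log\big((1-U^2Y^2)/(1-U^2)\big)$. By Lemma \ref{quant},
\begin{equation}\label{tail}
G_{ij}\ge\E\,\varphi\big(\alpha(L+\log\omega)\big)
=\int_0^\infty\alpha(1-e^{-\alpha t})\,\Pp(L>t-\log\omega)\,dt .
\end{equation}
Let $Z=1-Y^2$. Lemma \ref{logc} gives $\E Z\ge z$ and
$\E Z^2\le\min(1,2\E Z)\,\E Z$. By the Cauchy--Schwarz inequality, for $s>0$
\begin{align*}
\Pp(L>s)=\E\frac Z{Z+e^s-1}&\ge\frac{(\E Z)^2}{\E Z^2+(e^s-1)\E Z}\\
&\ge\frac z{\min(1,2z)+e^s-1}=z\sum_{l=1}^\infty(1-2z)_+^{\,l-1}e^{-ls}.
\end{align*}
Substituting this in \eqref{tail}, we get \eqref{G0}.

For \eqref{G1}, keep the first term and take $\omega=(m/\lambda_j)^{2/3}$.
This is allowed since $c_j/c_i\ge m/\lambda_j$ and $2/\pi<2/3$.

For \eqref{G2}, take
\begin{equation}\label{omega}
\omega^{-1}=1+\frac{2\eps}{\pi(\lambda_j-1)},
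\end{equation}
which is allowed by \eqref{exch} and Bernoulli's inequality. Comparison with
a geometric series gives
$G_{ij}\ge0.345\,z/(\omega^{-1}-0.32(1-2z))$, and this is \eqref{G2}. The
monotonicity of $b$ is clear.
\end{proof}

\section{Maximal sections of the cube and marginals of product measures}

Fix $j$, and suppose that $\lambda=\lambda_j$ is not an integer. Write
$\lambda=m+\vartheta$, $0<\vartheta<1$. By \eqref{sums}, $n_j\le m$. In Lemmas
\ref{large}--\ref{cluster} we show that, in all cases,
\begin{equation}\label{goal}
n_j\Gamma_j>\lambda^2\eta(\lambda).
\end{equation}
We begin with the right-hand side.

\begin{lemma}\label{eta}
We have
\begin{equation}\label{eta1}
\lambda^2\eta(\lambda)\le
\frac{\vartheta(1-\vartheta)\lambda^{4/3}}{2(m(m+1))^{2/3}},
\end{equation}
and
\begin{equation}\label{eta2}
\lambda^2\eta(\lambda)<0.131,\qquad
\frac{\lambda^2\eta(\lambda)}{\lambda-1}<\frac{0.13}{m-1/2}.
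\end{equation}
\end{lemma}

\begin{proof}
From $\log\lambda=\int_0^\infty((s+1)^{-1}-(s+\lambda)^{-1})\,ds$ we get
$$\eta(\lambda)=\vartheta(1-\vartheta)\int_0^\infty
\frac{ds}{(s+m)(s+m+1)(s+\lambda)}.$$
The denominator is at least $\big(s+(m(m+1)\lambda)^{1/3}\big)^3$, which
proves \eqref{eta1}.

Let $M=m+1/2$ and $h=|\lambda-M|$. Then
$\vartheta(1-\vartheta)\le e^{-4h^2}/4$ and $M^2/(m(m+1))\le25/24$, so
$$\lambda^2\eta(\lambda)\le0.1285\,e^{-4h^2}(\lambda/M)^{4/3}.$$
Since $(\lambda/M)^{4/3}\le e^{8h/15}$, this is at most
$0.1285\,e^{4/225}<0.131$. The logarithmic derivative of
$\lambda^{4/3}/(\lambda-1)$ has absolute value at most $1/3$ on $[2,\infty)$.
Hence
$$\frac{M-1}{\lambda-1}\,\lambda^2\eta(\lambda)\le0.1285\,e^{h/3-4h^2}
\le0.1285\,e^{1/144}<0.13. \qedhere$$
\end{proof}

\begin{lemma}\label{large}
The inequality \eqref{goal} holds if $n_j\ge3$, and also if $n_j=m=2$.
\end{lemma}

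\begin{proof}
Let $n_j\ge3$, so that $m\ge3$. The function $\psi(p)=2p(1-p)/(3-p)$ is
concave on $[0,1]$ and vanishes at the endpoints. The minimum of
$\sum\psi(p_i)$ over the polytope $\{p\in[0,1]^n:\sum p_i=\lambda\}$ is
attained at a vertex, so it equals $\psi(\vartheta)$. By \eqref{sums} and
\eqref{G1},
$$n_j\Gamma_j\ge0.69\Big(\frac m\lambda\Big)^{2/3}
\frac{\vartheta(1-\vartheta)}{1-\vartheta/3}.$$
By \eqref{eta1},
$\lambda^2\eta(\lambda)\le\frac12\vartheta(1-\vartheta)(\lambda/m)^{2/3}$.
The claim follows because
$(1-\vartheta/3)(\lambda/m)^{4/3}\le(1+\vartheta/3)^{1/3}<1.38$.

Let $n_j=m=2$. If $v_i\ne\pm v_j$, then
$2v_j\otimes v_j+v_i\otimes v_i\le I$. So the Gram matrix of $\sqrt2v_j$ and
$v_i$ is bounded by the identity, and $2(v_i,v_j)^2\le(1-2c_j)(1-c_i)$. Since
$c_i\ge1/3$, we get $\mu_{ij}^2\le\lambda(\lambda-2)/3$. The sum of
$\mu_{ij}^2$ over these $i$ is $\vartheta$, so \eqref{G1} gives
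$$2\Gamma_j\ge1.38\Big(\frac2\lambda\Big)^{2/3}
\frac{\vartheta(1-\vartheta)(\lambda+1)}{9+2\lambda-\lambda^2}.$$
We have $2.76\cdot12^{2/3}>14.4$. In view of \eqref{eta1}, it is enough to
check that
$$14.4(\lambda+1)-\lambda^2(9+2\lambda-\lambda^2)
=(\lambda^2-\lambda-5)^2+(4.4\lambda-10.6)$$
is positive on $[2,3]$. For $\lambda\ge2.41$ the linear term is positive. For
$2\le\lambda\le2.41$ it is at least $-1.8$, while the square exceeds $2.5$.
\end{proof}

In the remaining cases Lemma \ref{gain} alone is too weak, because the
multiplicity $n_j$ is small. Here we use the results of Section 2 on merging.

\begin{lemma}\label{small}
The inequality \eqref{goal} holds if $n_j\le2$ and $n_j<m\le16$.
\end{lemma}

\begin{proof}
The sum of $\mu_{ij}^2$ over the indices with $v_i\ne\pm v_j$ is
$\lambda-n_j$, and $n_j(\lambda-n_j)\ge\lambda-1$. So it suffices to show
that $G_{ij}>\lambda^2\eta(\lambda)/(\lambda-1)$ for each such $i$. Put
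$\nu=1-|\mu_{ij}|$, so that $\eps=\nu(2-\nu)$ in \eqref{G2}. By Lemma
\ref{pair}, $\nu\ge R(\lambda)(1-\nu)^3$. Note that $R$ decreases on
$[m,m+1]$.

Let $m=2$. Then $R(\lambda)=64(\lambda-1)/(9\lambda^4)$. In each row of the
following table, the second and fourth columns show that $\nu\ge\nu_0$. The
bound for $b$ is computed at $\eps=\nu_0(2-\nu_0)$ and at the left endpoint
of the interval. The last column comes from \eqref{eta2}.
$$
\begin{array}{c|c|c|c|c|c|c}
\lambda&R(\lambda)\ge&\nu_0&\frac{\nu_0}{(1-\nu_0)^3}\le&b\le&G_{ij}\ge&
\frac{\lambda^2\eta(\lambda)}{\lambda-1}\le\\[3pt]\hline
{[2,\,2.4]}&0.300&0.170&0.298&3.91&0.088&0.0867\\
{[2.4,\,2.6]}&0.248&0.150&0.245&3.95&0.087&0.0867\\
{[2.6,\,2.8]}&0.208&0.134&0.207&4.15&0.083&0.0819\\
{[2.8,\,3]}&0.175&0.115&0.166&4.51&0.076&0.0728
\end{array}
$$

Let $3\le m\le16$. Then
$$R(\lambda)\ge R_m:=\frac{8m}{(m+1)^3}\Big(1+\frac1m\Big)^{-m-1}.$$
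From $\nu\ge R_m(1-3\nu)$ we get $\nu\ge\nu_0:=(3+1/R_m)^{-1}$. Here
$\nu_0<0.1$, since $R_m\le3/(8e)$. For $\eps_0=\nu_0(2-\nu_0)$ we have
$\eps_0<0.2$ and
$$\frac1{\eps_0}=\frac1{2\nu_0}+\frac1{2(2-\nu_0)}\le\frac1{2R_m}+1.764 .$$
Using $(1+1/m)^{m+1}\le e(1+1/(2m))$, we obtain
$$b(\eps,\lambda)\le b(\eps_0,3)\le\frac{0.34}{R_m}+2.54
\le0.116\,\frac{(m+1)^3(m+1/2)}{m^2}+2.54 .$$
The last expression is convex in $m$. It is less than $5.5$ at $m=3$ and less
than $39.3$ at $m=16$. Hence it is less than $2.65(m-1/2)$ for $3\le m\le16$.
Thus $G_{ij}>0.13/(m-1/2)$, and \eqref{eta2} finishes the proof.
\end{proof}

For large $m$ we merge a whole cluster of vectors.

\begin{lemma}\label{cluster}
The inequality \eqref{goal} holds if $n_j\le2$ and $m\ge17$.
\end{lemma}

\begin{proof}
By \eqref{eta2}, it suffices to show that $\Gamma_j>0.131$. Suppose not.
Change signs so that all the $\mu_{ij}$ are non-negative, and put
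$$\nu_i=1-\mu_{ij},\quad J=\Big\{i:\nu_i\le\frac1{3\lambda}\Big\},\quad
N=|J|,\quad W=\frac N\lambda,\quad\sigma=\sum_{i\in J}\nu_i .$$

If $i\in J$, then $\nu_i\le1/51$. With $\omega$ as in \eqref{omega}, we have
$\omega\ge0.998$, $z\ge1.94\nu_i$ and $\omega(1-2z)\ge0.92$. The first five
terms of the series in \eqref{G0} add up to more than $0.53$. Hence
$G_{ij}\ge1.02\nu_i$ and $\mu_{ij}^2G_{ij}\ge0.98\nu_i$ (this is trivial if
$\nu_i=0$).

If $i\notin J$, then $\eps\ge0.66/\lambda$. So $b(\eps,\lambda)\le1.1\lambda$
and $G_{ij}\ge0.31/\lambda$. Since
$\sum_{i\notin J}\mu_{ij}^2\ge\lambda-N$, we get
\begin{equation}\label{split}
0.131\ge\Gamma_j\ge0.98\,\sigma+0.31(1-W)_+ .
\end{equation}
In particular, $\sigma\le0.134$, $W\ge0.577$ and $N\ge10$.

Define $v,\Lambda,\beta$ for the set $J$ as in Lemma \ref{merge}. Since
$N>n_j$, we have $\beta>0$. By \eqref{exch}, and by projecting $v$ onto
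$v_j$,
\begin{equation}\label{bl}
\beta\le\sum_{i\in J}|v_i-v_j|^2\le\frac{2\sigma}{\lambda-1}\le0.017,\qquad
\Lambda\ge W\Big(1-\frac\sigma N\Big)^2\ge0.973\,W\ge0.56 .
\end{equation}
For $i,l\in J$ we have $|v_i+v_l|\ge2(50/51)\lambda^{-1/2}$ and
$D_{il}\le17^{-2}$. So \eqref{wedge} gives
$D_{il}\ge0.96\,|v_i-v_l|^2/\lambda$, and
$$\sum_{i,l\in J,\ i<l}D_{il}\ge0.96\,N\beta/\lambda .$$
The left-hand side is the second elementary symmetric function of the
eigenvalues of $\sum_{i\in J}v_i\otimes v_i$. This matrix has trace
$\Lambda+\beta$. If $\rho$ is its largest eigenvalue, the symmetric function
is at most $(\Lambda+\beta)(\Lambda+\beta-\rho)$. On the other hand, the sum
of the squared distances from the $v_i$, $i\in J$, to the line $\R v$ is at
least $\Lambda+\beta-\rho$. Averaging over all signs $\delta_i$, we find a
choice for which
$$d^2\ge\frac{\Lambda+\beta-\rho}{N^2}\ge
\frac{0.96\,\beta}{N\lambda(\Lambda+\beta)} .$$
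Lemma \ref{merge} and \eqref{bl} now give
$$\beta\ge0.96\,(1-\beta)^2\,\frac\Lambda{\Lambda+\beta}\cdot
\frac{A^2\Lambda^3}{N\lambda}\ge0.828\,\frac{A^2W^2}{\lambda^2}.$$
Since $A^2/\lambda\ge(1+1/m)^{-m-1}\ge(17/18)^{18}>0.357$, it follows that
$\sigma\ge(\lambda-1)\beta/2\ge0.139\,W^2$. The right-hand side of
\eqref{split} is then at least $0.136\,W^2+0.31(1-W)_+\ge0.136$, a
contradiction.
\end{proof}

We can now complete the induction.

\begin{theorem}
Let $1\le k\le n$ and $n=mk+r$, where $0\le r<k$. For every $k$-dimensional
subspace $H$ of $\R^n$,
$$\vol_k([-1,1]^n\cap H)\le2^k\,m^{(k-r)/2}(m+1)^{r/2}.$$
Equality holds if $H$ is spanned by $k$ vectors with coordinates $0,\pm1$
whose supports partition $\{1,\dots,n\}$ into sets of size $m$ or $m+1$. For
$n\ge2k$ there are no other cases of equality.
\end{theorem}

\begin{proof}
A subspace of the stated form cuts the cube in a box with $k-r$ edges of
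length $2\sqrt m$ and $r$ edges of length $2\sqrt{m+1}$, so it gives
equality. For $m=1$ the inequality is Ball's second bound in \eqref{ball}.

Let $m\ge2$. The case $k=1$ of \eqref{main}, with its cases of equality, was
treated in Section 2. Let $k\ge2$, assume \eqref{main} in dimension $k-1$,
and let $V$ be any extremal system in $\R^k$. Consider the $j$-th term of the
sum in Proposition \ref{rem}. If $\lambda_j$ is not an integer, this term is
negative by Lemmas \ref{large}, \ref{small} and \ref{cluster}. If
$\lambda_j\in\{m,m+1\}$, then $\eta(\lambda_j)=0$ and the term equals
$-c_j^3n_j\Gamma_j\le0$.

Since $\Phi(V)\ge A^kB^n$, all the terms vanish and $\Phi(V)=A^kB^n$. This
proves \eqref{main} in dimension $k$, and with it the inequality of the
theorem.

Moreover, $\lambda_j\in\{m,m+1\}$ and $\Gamma_j=0$ for every $j$. By
\eqref{G1}, any two vectors of $V$ are either orthogonal or equal up to sign,
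and $n_j=\lambda_j$ by \eqref{sums}. If $H$ gives equality, then the
projections of the standard basis onto $H$ form an extremal system. Hence $H$
has the stated form.
\end{proof}

Let $\xi$ be a random vector in $\R^n$ whose coordinates are independent and
have densities bounded by $1$. Rudelson and Vershynin \cite{RV} proved that
its $(n-k)$-dimensional marginals have densities at most $C^{n-k}$, with an
absolute constant $C$. In \cite{LPP} this bound was replaced by the
right-hand side of \eqref{ball}. The known reduction to the cube (see
\cite{LPP,MMX}) now gives the exact constant.

\begin{corollary}
Let $1\le k<n$, and let $E$ be a subspace of $\R^n$ of codimension $k$. The
density of the orthogonal projection of $\xi$ onto $E$ is at most $C(n,k)$
almost everywhere. This bound is the best possible for every $n$ and $k$.
\end{corollary}

\begin{proof}
Let $f_i\le1$ be the densities of the coordinates, and let $H=E^\perp$. The
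density of the projection at $y\in E$ is $\int_H\prod_if_i(y_i+x_i)\,dx$. Drop
the factors for which $x_i$ vanishes identically on $H$. By the
Brascamp--Lieb--Luttinger inequality \cite{BLL}, the integral does not
decrease when each remaining function $f_i(y_i+\cdot)$ is replaced by its
symmetric decreasing rearrangement $f_i^*$.

For a fixed $i$, the new integral has the form $\int_\R f_i^*g$. The function
$g$ is even and non-increasing on $[0,\infty)$, because it is a mixture of
marginals of indicators of symmetric convex sets. So the integral does not
decrease when $f_i^*$ is replaced by the indicator of $[-1/2,1/2]$. Doing this
for each $i$ in turn, we arrive at $2^{-k}\vol_k(Q_n\cap H)\le C(n,k)$.

If $\xi$ is uniform in $[-1/2,1/2]^n$ and $H$ gives equality in Theorem 1,
then the density of the projection is continuous at the origin and equals
$C(n,k)$ there.
\end{proof}

\end{document}
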